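\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\FI}{\mathbf{FI}}
\newcommand{\OI}{\mathbf{OI}}
\newcommand{\defn}[1]{\textit{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}

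\title[Tensors of arbitrary order]{Noetherianity and excluded minors for\\ tensors of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \defn{minor} of a tensor is obtained by grouping its factors into blocks and applying a linear map to each block. A \defn{$\Delta$-variety} is a Zariski closed, minor-closed class of tensors of all orders and sizes. We prove that $\Delta$-varieties satisfy the descending chain condition, and that each one is cut out by equations of bounded degree. Draisma and Kuttler obtained such a degree bound under the assumption that flattenings have bounded rank. We also prove a structure theorem: a tensor that excludes a fixed minor is a sum of boundedly many tensors, each of which is a pure tensor perturbed in boundedly many factors at a time. Finally, we combine our methods with the noetherianity theorems of Cohen and Laudone--Snowden to treat tensors indexed by combinatorial structures. This gives degree bounds for phylogenetic models with an arbitrary finite symmetry group.
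\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Many varieties come in infinite families, and one would like to know when the equations of the whole family come from finitely many of its members. Cohen's theorem \cite{Cohen1, Cohen2} says that this is so when the coordinates are indexed by a finite set and the family is closed under passing to subsets. Laudone and Snowden \cite{LS} extended this to coordinates indexed by other combinatorial structures, such as trees. Their criterion asks that monomials be well-quasi-ordered, and they show that a condition of this kind is necessary. It already fails for coordinates $x_{i,j}$ indexed by pairs, since cycles form an antichain \cite[\S 3.3]{LS}.

Families of tensors lie far beyond this boundary. The coordinates of a tensor in $(K^2)^{\otimes n}$ are indexed by all subsets of an $n$-element set, so pairs, triples, and so on occur at once. However, tensors admit one more operation: several factors can be regarded as a single factor. Snowden \cite{Snowden} introduced \defn{$\Delta$-varieties} to describe the families that respect it. Two large parts of the resulting finiteness problem have been solved. Draisma and Kuttler \cite{DK2} treated tensors of arbitrary order whose flattenings have bounded rank, and Draisma \cite{Draisma} treated arbitrary tensors of a fixed order. In this paper we remove both restrictions.

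\subsection{Tensor minors}

Fix an algebraically closed field $K$ of any characteristic. A \defn{format} is a family $V=(V_i)_{i \in I}$ of finite dimensional vector spaces, indexed by a non-empty finite set of \defn{sites}. A \defn{tensor} of format $V$ is an element of $\bT(V)=(\bigotimes_i V_i)^*$, and its \defn{order} is $\# I$. Given a partition of $I$ into non-empty blocks $(I_j)_{j \in J}$ and linear maps
\begin{displaymath}
\phi_j \colon V'_j \to \bigotimes_{i \in I_j} V_i,
\end{displaymath}
we can pull $T \in \bT(V)$ back to a tensor of format $V'$. The tensors obtained in this way are the \defn{minors} of $T$. A \defn{$\Delta$-variety} $X$ assigns to each format a Zariski closed subset $X(V) \subset \bT(V)$, in such a way that minors of members of $X$ are members of $X$. It is \defn{proper} if it does not contain all tensors.

\begin{example} \label{ex:local}
A tensor $T$ is \defn{$k$-local} if there are linear forms $\xi_i \in V_i^*$ such that
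\begin{displaymath}
T=\sum_{S \subset I,\ \# S \le k} T_S \otimes \bigotimes_{i \notin S} \xi_i
\end{displaymath}
for some multilinear forms $T_S$ on $\prod_{i \in S} V_i$. This property passes to minors. Thus the closure of the set of sums of $s$ such tensors is a $\Delta$-variety, which we denote $\sigma_s O_k$. It is the cone over the $s$th secant variety of the $k$th osculating variety of the Segre variety. For $k=0$ it consists of the tensors of border rank at most $s$. For $k \ge 2$ it contains every matrix, and so is not covered by \cite{DK2}.
\end{example}

Here is our first main result.

\begin{theorem} \label{thm:dcc}
Every descending chain of $\Delta$-varieties stabilizes.
\end{theorem}

We deduce this from a more precise statement. A \defn{contraction} of $T$ to a subset $P \subset I$ is obtained by substituting a vector $v_i \in V_i$ at each site $i \notin P$. An \defn{$r$-sample} of $T$ is obtained by contracting to a set $P$ with $1 \le \# P \le r$, and then pulling back along linear maps $K^r \to V_i$ for $i \in P$.

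\begin{theorem} \label{thm:sample}
For every $\Delta$-variety $X$ there is an integer $r$ such that a tensor belongs to $X$ if and only if all of its $r$-samples do. In particular, $X(V)$ is cut out set-theoretically by polynomials whose degrees are bounded independently of $V$.
\end{theorem}

For each $P$ it is enough to test one generic sample. So membership of an order $n$ tensor in $X$ can be decided from $O(n^r)$ values of the multilinear form, even though the tensor has exponentially many entries.

\subsection{Excluded minors}

Our second main result says that every proper $\Delta$-variety is contained in one of the varieties of Example~\ref{ex:local}. It plays the role for tensors that the excluded minor theorems of Robertson and Seymour play for graphs.

\begin{theorem} \label{thm:structure}
The following conditions on a class of tensors are equivalent:
\begin{enumerate}[(a)]
\item Some tensor is not a minor of any member of the class.
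\item The class is contained in a proper $\Delta$-variety.
\item For some $k$, every member of the class is a sum of $k$ tensors that are $k$-local.
\end{enumerate}
\end{theorem}

No closure is taken in (c). Put $N=1+\sum_i \dim V_i$. The tensors in (c) depend on at most $k(N+N^k)$ parameters, so we obtain a gap between polynomial and exponential growth.

\begin{corollary}
If $X$ is a proper $\Delta$-variety then $\dim X(V)$ is bounded by a polynomial in $\sum_i \dim V_i$.
\end{corollary}

\subsection{Combinatorial structures}

Some families of interest are closed under contraction, but not under general minors. Let $\cC$ be an $\FI$-concrete category in the sense of \cite{LS}: each object $D$ has a finite underlying set $\vert D \vert$, and morphisms induce injections. For $N \ge 1$, let $R^N$ be the system of polynomial rings $R^N_D=K[x_{i,j}]_{i \in \vert D \vert,\, 1 \le j \le N}$. It is \defn{noetherian} if systems of ideals compatible with the morphisms of $\cC$ satisfy the ascending chain condition. This holds for all $N$ when $\cC$ is $\FI$ or $\OI$ \cite[\S 2.6]{LS}. It also holds for boron trees, by the argument of \cite[\S 4]{LS} with weights in $\bN^N$.

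Fix a finite dimensional space $U$, and put $\bT_D=(U^{\otimes \vert D \vert})^*$. A \defn{tensor family} on $\cC$ consists of closed subsets $X_D \subset \bT_D$ with the following property: for every morphism $\phi \colon D' \to D$, contracting a member of $X_D$ to the image of $\phi$ gives a member of $X_{D'}$. A tensor has \defn{flattening rank} at most $k$ if all of its minors of order two have rank at most $k$.

\begin{theorem} \label{thm:family}
Suppose $R^N$ is noetherian for all $N$. Let $X$ be a tensor family on $\cC$ whose members have flattening rank at most $k$. Then $X_D$ is cut out set-theoretically by polynomials whose degrees are bounded independently of $D$.
\end{theorem}

The case $\cC=\FI$ has the following consequence in algebraic statistics; see \S \ref{ss:phylo} for definitions. It was proved for abelian $G$ by Draisma and Eggermont \cite{DE1}.

\begin{theorem} \label{thm:phylo}
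Suppose $K$ has characteristic zero, and let $G$ be any finite group acting on a finite alphabet. The $G$-equivariant model on a tree is cut out set-theoretically by polynomials whose degrees are bounded independently of the tree.
\end{theorem}

\subsection{Related work}

To our knowledge the theorems above are new. They build on the following work.
\begin{itemize}
\item The theory of $\Delta$-modules \cite{Snowden, SS} shows that the equations of a $\Delta$-variety in any one degree are finitely generated. It gives no bound on the degree.
\item Lemma~\ref{lem:reconstruct} recovers a tensor from a small part of its entries. For determinantal equations this idea is due to Draisma and Kuttler \cite{DK2}.
\item The induction in \S \ref{s:array} follows Draisma's method \cite{Draisma} of shifting and inverting a derivative. Its conclusion is related to the shift theorem of \cite{BDES}. A different combination of linear and permutation symmetry is studied in \cite{CDDEF}.
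\item For exterior powers, bounded Pl\"ucker varieties were treated in \cite{DE2}, and Nekrasov \cite{Nekrasov} removed the boundedness assumption.
\item For tensors of a fixed order, the counterpart of Theorem~\ref{thm:structure} is the universality of tensors of high strength \cite{BDE, KZ, BDDE}.
\end{itemize}

\subsection{Outline}

The usual noetherian induction meets an obstacle here. A minor on which a given polynomial is non-zero may use all the sites of a tensor, leaving none to work with. We avoid this by studying a sequence of tensors through the equations that its bounded samples satisfy in the limit. This reduces the problem to \defn{arrays}, which are collections of forms involving boundedly many sites each.

We treat arrays in \S \ref{s:array}. In \S \ref{s:tensor} we prove Theorems~\ref{thm:dcc}, \ref{thm:sample}, and~\ref{thm:structure}. These two sections use no noetherianity result beyond Hilbert's basis theorem. In \S \ref{s:family} we prove Theorems~\ref{thm:family} and~\ref{thm:phylo}.

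Throughout, we fix a non-principal ultrafilter on $\bN$. A statement holds for \defn{almost all} $n$ if the set where it holds belongs to the ultrafilter. Our sequences need only be defined for almost all $n$. A \defn{characteristic power} is a power $q=p^e$ with $e \ge 0$ if $K$ has characteristic $p>0$, and is $q=1$ otherwise.

\section{Arrays} \label{s:array}

\subsection{Definitions}

A \defn{type} consists of a finite set $P$ of \defn{fixed sites}, a finite set $\Lambda$ of \defn{components}, and, for each $\lambda \in \Lambda$, a subset $F_\lambda \subset P$ and an integer $\ell_\lambda \ge 0$. A format for this type consists of a finite set $L$ of \defn{free sites} and finite dimensional spaces $(V_i)_{i \in P \sqcup L}$.

\begin{definition}
An \defn{array} $A$ of this type and format consists of a multilinear form $A_{\lambda,S}$ on $\prod_{i \in F_\lambda \cup S} V_i$ for each $\lambda \in \Lambda$ and each $S \subset L$ with $\# S=\ell_\lambda$.
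\end{definition}

We fix a basis in each space. The values of the forms on basis vectors are the \defn{entries} of $A$, and they are coordinates on the affine space of arrays of the given format. A component with $F_\lambda=\emptyset$ and $\ell_\lambda=0$ is a single scalar.

Let $(V'_a)_{a \in P \sqcup L'}$ be a second format. Put $I_a=\{a\}$ for $a \in P$. Choose pairwise disjoint, possibly empty, \defn{blocks} $I_a \subset L$ for $a \in L'$. Finally, choose linear maps $\psi_i \colon V'_a \to V_i$ for all $a \in P \sqcup L'$ and $i \in I_a$. The corresponding \defn{minor} $A'$ of $A$ is defined by
\begin{equation} \label{eq:minor}
A'_{\lambda,S}\big((w_a)_{a \in F_\lambda \cup S}\big) = \sum_{(i_a)} A_{\lambda, \{i_a \,:\, a \in S\}}\big((\psi_{i_a} w_a)_{a \in F_\lambda \cup S}\big),
\end{equation}
where $(i_a)$ runs over $\prod_{a \in F_\lambda \cup S} I_a$. We say that this minor \defn{uses} the free sites in $\bigcup_{a \in L'} I_a$. A minor of a minor is a minor. Deleting or relabeling free sites gives a minor, and scalar components are unchanged in every minor.

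\begin{lemma} \label{lem:support}
Let $g$ be a polynomial on the arrays of some format. There is a constant $C$ such that if $g$ is non-zero on a minor of an array $A$, then it is non-zero on a minor of $A$ that uses at most $C$ free sites.
\end{lemma}

\begin{proof}
Fix the blocks. The value of $g$ on the minor is a non-zero polynomial in the matrix entries of the $\psi_i$. Its degree is at most a constant $C$ depending only on $g$ and the type. Choose a monomial of this polynomial and set all variables not occurring in it to zero. The result is still non-zero, and so it takes a non-zero value. Now at most $C$ of the $\psi_i$ are non-zero, and the free sites with $\psi_i=0$ can be removed from the blocks.
\end{proof}

The following observation will let us solve for one entry in terms of others.

\begin{lemma} \label{lem:coeff}
Let $f$ be a polynomial in $x^q$ and some other variables, where $q$ is a characteristic power, and put $h=\partial f/\partial(x^q)$. Let $E$ be a non-empty finite set, and put $t^E=\prod_{a \in E} t_a$. For $x$ and each of the other variables, substitute a polynomial of degree at most one in each $t_a$, with indeterminate coefficients. Let $y$ be the coefficient of $t^E$ in the polynomial substituted for $x$. Then the coefficient of $(t^E)^q$ in the result is $h_0 y^q-\Phi$, where $h_0$ is the value of $h$ on the constant terms and $\Phi$ does not involve $y$.
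\end{lemma}

\begin{proof}
The indeterminate $y$ enters only through $y^q (t^E)^q$. A term containing this factor contributes to the coefficient of $(t^E)^q$ only if its remaining factors are all constant terms.
\end{proof}

\subsection{Limits}

Let $A_\bullet=(A_n)$ be a sequence of arrays of one type and of varying formats. A polynomial $g$ on the arrays of some format is a \defn{limit equation} of $A_\bullet$ if, for almost all $n$, it vanishes on every minor of $A_n$ of that format. The limit equations in each format form an ideal. Let $Z(A_\bullet)$ be the class of arrays that satisfy all limit equations of their format. Pulling back a limit equation along a minor operation gives a limit equation, so $Z(A_\bullet)$ is closed under minors.

We will show that almost all $A_n$ belong to $Z(A_\bullet)$. Theorem~\ref{thm:structure} requires something stronger.

\begin{definition}
Let $A$ be an array with free sites $L$, and let $L_0 \subset L$. Replace each $i \in L \setminus L_0$ by infinitely many \defn{clones} $(i,0), (i,1), \ldots$, each carrying the space $V_i$, and identify $i$ with $(i,0)$. A \defn{cloning of $A$ outside $L_0$} is an extension of $A$ to an array on this enlarged set of free sites that is invariant under permuting the clones of each site.
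\end{definition}

Each form in an array involves finitely many sites, so it causes no difficulty to have infinitely many free sites. We say that a cloning \defn{lies in} $Z(A_\bullet)$ if its restriction to every finite set of free sites does.

\begin{theorem} \label{thm:array}
Let $A_\bullet$ be a sequence of arrays of one type. There is a constant $C$ such that, for almost all $n$, the array $A_n$ has a cloning outside a set of at most $C$ free sites that lies in $Z(A_\bullet)$. In particular, $A_n \in Z(A_\bullet)$ for almost all $n$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:array}}

Define the \defn{rank} of a component $\lambda$ to be $(\ell_\lambda, \# F_\lambda)$, and order ranks lexicographically. To compare two types, consider the largest rank at which their numbers of components differ; the type with fewer components of that rank is the smaller one. This relation is well-founded, and we argue by induction on it.

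Suppose all components are scalars. Then the limit equations form an ideal in one polynomial ring, independent of the format. This ideal has finitely many generators, and almost all $A_n$ satisfy them. There is nothing to clone, so the result holds.

Otherwise, let $\mu$ be a component of maximal rank. Let $A_n^-$ be the result of deleting this component from $A_n$. We regard polynomials on arrays as polynomials in the $\mu$-entries, whose coefficients are polynomials in the other entries.

Suppose first that all coefficients of all limit equations of $A_\bullet$ are limit equations of $A^-_\bullet$. By induction, almost all $A_n^-$ have a cloning in $Z(A^-_\bullet)$ outside a bounded set. We extend it to a cloning of $A_n$ as follows. If a set $S$ contains two clones of one site, its $\mu$-form is zero. Otherwise we use the $\mu$-form of $A_n$ on the corresponding original sites. This cloning lies in $Z(A_\bullet)$, and we are done.

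We may therefore assume that some limit equation $f$ of $A_\bullet$ has a coefficient that is not a limit equation of $A^-_\bullet$. We proceed in four steps.

\medskip\noindent\textit{Step 1: a non-vanishing derivative.}
Choose such an $f$ of least degree in the $\mu$-entries. This degree is positive. After discarding terms, we may assume that no non-zero coefficient of $f$ is a limit equation of $A^-_\bullet$. Let $x$ be a $\mu$-entry occurring in $f$. Let $q$ be the largest characteristic power dividing all exponents of $x$ in $f$, and put $h=\partial f/\partial(x^q)$. Then $h \ne 0$, its degree in the $\mu$-entries is smaller than that of $f$, and its coefficients are scalar multiples of coefficients of $f$. By minimality, $h$ is not a limit equation of $A_\bullet$.

Thus for almost all $n$ the polynomial $f$ vanishes on all minors of $A_n$, while $h$ is non-zero on some minor. From now on we consider only these $n$. We fix such a minor, with blocks $I_a$ and maps $\psi_i$, and call it the \defn{witness}. By Lemma~\ref{lem:support}, we may assume that the set $Q$ of free sites it uses has bounded size. The sizes of its blocks are then the same for almost all $n$, so we can identify $Q$, with its partition into blocks, for these $n$. For $i \in P \cup Q$, call the images of the basis vectors under $\psi_i$ the \defn{reference vectors} at $i$. They are indexed by a finite set that does not depend on $n$.

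\medskip\noindent\textit{Step 2: a smaller type.}
We build an array $\hat{A}_n$ with fixed sites $P \sqcup Q$, whose free sites are the remaining free sites of $A_n$. Its components are the triples $(\lambda,R,c)$, where $\lambda \in \Lambda$, the set $R \subset Q$ has at most $\ell_\lambda$ elements, and $c$ selects the index of a reference vector at some of the sites in $F_\lambda \cup R$. For a set $S$ of $\ell_\lambda-\# R$ free sites, the corresponding form is $(A_n)_{\lambda, R \cup S}$ with the selected reference vectors substituted.

The rank of $(\lambda,R,c)$ is smaller than that of $\lambda$ unless $R$ and $c$ are both empty, in which case the ranks agree. Let $B_n$ be the result of deleting the component $\hat{\mu}=(\mu,\emptyset,\emptyset)$ from $\hat{A}_n$. Since $\mu$ has maximal rank, $B_n$ has smaller type than $A_n$. The entries of the witness are sums of scalar components of $B_n$. Hence the value of $h$ on the witness is $H(B_n)$, for a polynomial $H$ in the scalar components that does not depend on $n$. We have $H(B_n) \ne 0$.

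\medskip\noindent\textit{Step 3: solving for $\hat{\mu}$.}
Fix a format for the type of $\hat{A}_n$, and let $y$ be a $\hat{\mu}$-entry. We claim that there is a polynomial $\Phi_y$ in the entries of the components other than $\hat{\mu}$ such that
\begin{equation} \label{eq:solve}
H y^q = \Phi_y
\end{equation}
holds on every minor $\hat{A}'$ of every $\hat{A}_n$ in this format.

Say that $x$ is the entry of $\mu$ at the set $S$ and the basis vectors $(e_a)_{a \in E}$, where $E=F_\mu \cup S$. This set is non-empty, as $\mu$ is not a scalar. The entry $y$ also involves $\ell_\mu$ free sites. Identify these with $S$, so that $y$ is the value of a form on basis vectors $(w_a)_{a \in E}$. Let $I'_a$ and $\psi'_i$ be the blocks and maps defining $\hat{A}'$.

We deform the witness using parameters $(t_a)_{a \in E}$. For each $a \in E$, enlarge the block $I_a$ to $I_a \cup I'_a$, using the zero map at any new site. Then add $t_a \psi'_i(w_a)$ to $\psi_i(e_a)$ for each $i \in I'_a$. The blocks remain disjoint, so this is a minor of $A_n$, and $f$ vanishes on it for all $t$.

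Expand an entry of this minor by \eqref{eq:minor}. For $E' \subset E$, the coefficient of $t^{E'}$ is a sum of entries of $\hat{A}'$ in which the arguments indexed by $E'$ are the $w_a$ and all other arguments are reference vectors. This expression does not depend on $n$ or on the choice of $\hat{A}'$. A $\hat{\mu}$-entry can occur only when we expand a $\mu$-entry and no reference vector is used. This happens only in the coefficient of $t^E$ in $x$, which equals $y$. Lemma~\ref{lem:coeff} now gives \eqref{eq:solve}.

\medskip\noindent\textit{Step 4: lifting.}
We claim that each $B \in Z(B_\bullet)$ with $H(B) \ne 0$ extends uniquely to a member of $Z(\hat{A}_\bullet)$. Since $q$th roots in $K$ exist and are unique, there is a unique extension $\hat{A}$ satisfying \eqref{eq:solve}. These identities are limit equations of $\hat{A}_\bullet$, which gives uniqueness.

For existence, let $g$ be a limit equation of $\hat{A}_\bullet$. Then $g^q$ is a polynomial in the $q$th powers of the entries. By substituting \eqref{eq:solve}, we find an integer $e$ and a polynomial $\tilde{g}$ not involving $\hat{\mu}$ such that $\tilde{g}=H^e g^q$ wherever \eqref{eq:solve} holds. Every minor of $B_n$ extends to a minor of $\hat{A}_n$, so $\tilde{g}$ is a limit equation of $B_\bullet$. Thus $\tilde{g}(B)=0$, and so $g(\hat{A})=0$. This proves the claim.

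By induction, almost all $B_n$ have a cloning in $Z(B_\bullet)$ outside a set $L_0$ of bounded size. Its scalar components are those of $B_n$, so the claim applies to each of its finite restrictions. By uniqueness, the resulting extensions are compatible with deleting sites and permuting clones. The extension of $B_n$ itself is $\hat{A}_n$, by \eqref{eq:solve}. We thus have a cloning of $\hat{A}_n$ in $Z(\hat{A}_\bullet)$.

Finally, keep only the components $(\lambda,R,\emptyset)$ and regard the sites in $Q$ as free again. This operation takes $\hat{A}_n$ to $A_n$. It takes minors of $\hat{A}_n$ to minors of $A_n$, and hence takes $Z(\hat{A}_\bullet)$ into $Z(A_\bullet)$. It therefore produces a cloning of $A_n$ outside $L_0 \cup Q$ that lies in $Z(A_\bullet)$. \qed

\section{Tensors} \label{s:tensor}

\subsection{Limits}

An \defn{$r$-minor} of a tensor is a minor of one of its $r$-samples. Thus it is obtained by contracting to at most $r$ sites, restricting to a subspace of dimension at most $r$ at each of them, and taking a minor.

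Let $T_\bullet$ be a sequence of tensors. A polynomial $g$ on some $\bT(V)$ is a \defn{limit equation} of $T_\bullet$ if the following holds for each $r$: for almost all $n$, the polynomial $g$ vanishes on all $r$-minors of $T_n$ of format $V$. The set of such $n$ is allowed to depend on $r$. Let $Z(T_\bullet)$ be the class of tensors satisfying all limit equations of their format. Since minors of $r$-minors are $r$-minors, this is a $\Delta$-variety. We will deduce the main theorems from the following result.

\begin{theorem} \label{thm:limit}
Let $T_\bullet$ be a sequence of tensors.
\begin{enumerate}[(a)]
\item Almost all $T_n$ belong to $Z(T_\bullet)$.
\item If $Z(T_\bullet)$ is proper then there is an integer $k$ such that almost all $T_n$ are sums of $k$ tensors that are $k$-local.
\end{enumerate}
\end{theorem}

\subsection{Frames} \label{ss:frame}

Fix a polynomial $f$ on $\bT(K^u, \ldots, K^u)$, where there are $d$ sites. Write $x_\beta$ for the coordinates, with $\beta \in \{1,\ldots,u\}^d$. Fix one index $\alpha$, and put $h=\partial f/\partial x_\alpha$.

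\begin{definition}
An \defn{$r$-frame} on a tensor $T$ of format $(V_i)_{i \in I}$ consists of:
\begin{itemize}
\item disjoint non-empty sets $P_1, \ldots, P_d \subset I$ whose union $P$ has at most $r$ elements;
\item subspaces $V_i^0 \subset V_i$ of dimension at most $r$, for $i \in P$;
\item vectors $b_{j,1}, \ldots, b_{j,u} \in \bigotimes_{i \in P_j} V_i^0$, for $1 \le j \le d$;
\item vectors $v_i \in V_i$, for $i$ in the set $L=I \setminus P$.
\end{itemize}
We require $h$ to be non-zero on the tensor with coordinates $T(\bigotimes_j b_{j,\beta_j} \otimes \bigotimes_{i \in L} v_i)$. The \defn{shape} of the frame is $(\# P_1, \ldots, \# P_d)$.
\end{definition}

Thus $T$ has an $r$-frame exactly when $h$ is non-zero on one of its $r$-minors. Fix such a frame. Given vectors $w_i \in V_i$ for $i \in I$, put $b_{j,0}=\bigotimes_{i \in P_j} w_i$. For $\beta \in \{0,\ldots,u\}^d$ and $E \subset L$, define
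\begin{displaymath}
T_{\beta,E}(w) = T\Big( \bigotimes_{j=1}^d b_{j,\beta_j} \otimes \bigotimes_{i \in E} w_i \otimes \bigotimes_{i \in L \setminus E} v_i \Big).
\end{displaymath}
This is a multilinear form in the $w_i$ with $i \in E \cup \bigcup_{\beta_j=0} P_j$. The forms $T_{\beta,E}$ with $\# E<d$ make up an array $A(T)$ with fixed sites $P$ and free sites $L$. It has one component for each pair $(\beta, \ell)$ with $\ell<d$, and its type depends only on the shape of the frame. Let $H$ be the polynomial $h$ applied to the scalar components. Then $H(A(T)) \ne 0$.

\begin{lemma} \label{lem:reconstruct}
Suppose $f$ vanishes on all $(r+d)$-minors of $T$, and let $E \subset L$ be a subset with a total order. Then $T_{\beta,E}(w)$ is a polynomial in $1/H(A(T))$ and the numbers $T_{\beta',E'}(w)$ with $E' \subset E$ and $\# E'<d$. This polynomial depends only on $f$, $\alpha$, $\beta$, and $\# E$.
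\end{lemma}

\begin{proof}
We use induction on $\# E$. If $\# E<d$ there is nothing to prove. Otherwise, let $i_1, \ldots, i_d$ be the first $d$ elements of $E$, and take parameters $(t_i)_{i \in E}$. Substitute $v_i$ at the sites of $L \setminus E$, and $v_i+t_iw_i$ at the sites of $E \setminus \{i_1, \ldots, i_d\}$. Then form the minor with blocks $P_j \cup \{i_j\}$ in which the $c$th basis vector of the $j$th copy of $K^u$ maps to
\begin{displaymath}
b_{j,c} \otimes v_{i_j} + \delta_{c,\alpha_j}\, t_{i_j}\, b_{j,\beta_j} \otimes w_{i_j}.
\end{displaymath}
This is an $(r+d)$-minor of $T$, so $f$ vanishes on it for all $t$. In each coordinate, the coefficient of $t^{E'}$ is either zero or of the form $T_{\beta',E'}(w)$. The coefficient of $t^E$ is $T_{\beta,E}(w)$ in the coordinate $x_\alpha$, and is zero in the others. By Lemma~\ref{lem:coeff} with $q=1$, the product $H(A(T)) \cdot T_{\beta,E}(w)$ is a universal polynomial in the $T_{\beta',E'}(w)$ with $E' \subsetneq E$.
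\end{proof}

These formulas can be applied to any array $A$ of the same type with $H(A) \ne 0$. Let its format be $(V'_a)_{a \in P \sqcup L'}$, and choose a total order on $L'$. We define a tensor $\rho(A)$ with the space $V'_a$ at each $a \in P$, and the space $K \oplus V'_a$ at each $a \in L'$. To give its entries, put basis vectors $w_a \in V'_a$ at the sites of $P \cup E$, where $E \subset L'$, and put $1 \in K$ at the remaining sites. The corresponding entry of $\rho(A)$ is the formula for $T_{(0,\ldots,0),E}(w)$, evaluated on the entries of $A$.

The entries of $\rho(A)$ are polynomials in $1/H(A)$ and the entries of $A$. Deleting a free site of $A$ corresponds to substituting $1 \in K$ at that site of $\rho(A)$. Lemma~\ref{lem:reconstruct} has the following immediate consequence.

\begin{corollary} \label{cor:rho}
Let $T$ be as in Lemma~\ref{lem:reconstruct}, and let $A$ be the pullback of $A(T)$ along linear maps $\theta_i \colon V'_i \to V_i$, for $i \in I$. For any order on $L$, the tensor $\rho(A)$ is the pullback of $T$ along the maps $\theta_i$ for $i \in P$, and $(c,w) \mapsto cv_i+\theta_i(w)$ for $i \in L$. In particular, $T$ is obtained from $\rho(A(T))$ by restricting to the subspaces $V_i \subset K \oplus V_i$.
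\end{corollary}

\subsection{Proof of Theorem~\ref{thm:limit}(a)} \label{ss:proof-a}

First suppose that almost all $T_n$ have the same order. Identify their sets of sites, and regard them as arrays with one component and no free sites. The minors of these arrays in a given format are $r$-minors of the tensors, for an $r$ depending only on the format. So the result follows from Theorem~\ref{thm:array}. Part (b) is clear in this case, since a tensor of order $k$ is $k$-local.

We may now assume that, for each $m$, almost all $T_n$ have order greater than $m$. We may also assume that $Z(T_\bullet)$ is proper. Let $f$ be a non-zero limit equation of least degree. By enlarging the spaces in its format, we may assume that it is defined on $\bT(K^u, \ldots, K^u)$, with $d$ sites. It is not constant, since almost all $T_n$ have a $d$-minor of this format. In characteristic $p$ it is not a $p$th power, since its $p$th root would be a limit equation as well. Hence some derivative $h=\partial f/\partial x_\alpha$ is non-zero.

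By minimality, $h$ is not a limit equation. So there is an $r$ such that almost all $T_n$ have an $r$-frame. We may assume that these frames have the same shape, and that $f$ vanishes on the $(r+d)$-minors of $T_n$. Put $A_n=A(T_n)$.

\begin{lemma} \label{lem:transfer}
Let $A \in Z(A_\bullet)$ satisfy $H(A) \ne 0$. Then $\rho(A)$ belongs to $Z(T_\bullet)$, and does not depend on the order chosen on the free sites.
\end{lemma}

\begin{proof}
Let $(V'_a)_{a \in P \sqcup L'}$ be the format of $A$. Consider one of the following functions: $g \circ \rho$, for a limit equation $g$ of $T_\bullet$; or the difference between the values of an entry of $\rho$ for two orders on $L'$. Multiply it by a power of $H$ to obtain a polynomial $\tilde{g}$. It suffices to show that $\tilde{g}$ is a limit equation of $A_\bullet$.

Let $A'$ be a minor of $A_n$ in this format, with blocks $I_a$ and maps $\psi_i$. By Lemma~\ref{lem:support}, we need only consider minors using a bounded number of free sites. For almost all $n$ we can also make all blocks non-empty, by adding unused sites with zero maps.

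Define a tensor $T'$ as follows. Contract $T_n$ by substituting $v_i$ at the unused free sites. Restrict to $V_i^0+\im(\psi_i)$ at each $i \in P$, and to $Kv_i+\im(\psi_i)$ at each used free site. Then regard each block $I_a$ as a single site $a$. The tensor $T'$ is an $r'$-minor of $T_n$, where $r'$ depends on neither $n$ nor $A'$. Hence, for almost all $n$ and all such $A'$, the polynomial $f$ vanishes on the minors of $T'$, and so does $g$ when it is present.

The tensor $T'$ has an $r$-frame with the same vectors $b_{j,c}$ and with $v_a=\bigotimes_{i \in I_a} v_i$. Put $\theta_a=\psi_a$ for $a \in P$, and
\begin{displaymath}
\theta_a(w)=\sum_{i \in I_a} \psi_i(w) \otimes \bigotimes_{i' \in I_a \setminus \{i\}} v_{i'} \qquad \text{for } a \in L'.
\end{displaymath}
Comparing with \eqref{eq:minor}, we see that $A'$ is the pullback of $A(T')$ along the $\theta_a$. By Corollary~\ref{cor:rho}, the tensor $\rho(A')$ is a minor of $T'$ that does not depend on the order on $L'$. Thus $\tilde{g}(A')=0$.
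\end{proof}

By Theorem~\ref{thm:array}, almost all $A_n$ belong to $Z(A_\bullet)$. For these $n$, the lemma gives $\rho(A_n) \in Z(T_\bullet)$. Since $T_n$ is a minor of $\rho(A_n)$, part (a) follows. \qed

\subsection{Proof of Theorem~\ref{thm:limit}(b)}

We keep the notation and assumptions of \S \ref{ss:proof-a}. Cloning will allow us to express $T_n$ through multiplication in a commutative algebra, and the equation $f$ will constrain that algebra.

By Theorem~\ref{thm:array}, almost all $A_n$ have a cloning in $Z(A_\bullet)$ outside a set $L_0$ of at most $C$ free sites. Fix such an $n$ for which $L_1=L \setminus L_0$ is non-empty, and put
\begin{displaymath}
W=\bigotimes_{i \in P} V_i \otimes \bigotimes_{i \in L_0} (K \oplus V_i), \qquad
\Sigma=\Sym\Big( \bigoplus_{i \in L_1} V_i \Big).
\end{displaymath}
Let $E$ be a finite set of clones. Restricting the cloning to $L_0 \cup E$ and applying $\rho$ gives a tensor $T^E$, which lies in $Z(T_\bullet)$ by Lemma~\ref{lem:transfer}. These tensors are compatible with substituting $1 \in K$ at a clone. By the second assertion of that lemma, they are also compatible with permuting the clones of each site. There is therefore a linear form $\tau$ on $W \otimes \Sigma$ such that
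\begin{equation} \label{eq:tau}
T^E\Big( z \otimes \bigotimes_{a \in E} (c_a,w_a) \Big) = \tau\Big( z \otimes \prod_{a \in E} (c_a+w_a) \Big)
\end{equation}
for all $E$ and all $z \in W$. Let $\cA$ be the quotient of $\Sigma$ by the ideal of elements $s$ such that $\tau$ vanishes on $W \otimes s\Sigma$. Put $M=u^{d-1}$.

\begin{lemma} \label{lem:dependent}
Let $s_{j,c} \in \cA$ be given for $1 \le j<d$ and $0 \le c<u$. Then the $M$ products $s_{1,c_1} \cdots s_{d-1,c_{d-1}}$ are linearly dependent.
\end{lemma}

\begin{proof}
Suppose not, and lift the $s_{j,c}$ to $\Sigma$. The pairing between $\cA$ and $W \otimes \Sigma$ defined by $\tau$ has no kernel in $\cA$. We can therefore choose $z_0, \ldots, z_{u-1} \in W \otimes \Sigma$ so that the numbers $\tau(s_{1,c_1} \cdots s_{d-1,c_{d-1}} z_{c_d})$ take any prescribed values. Choose them to be the entries of a tensor on which $f$ is non-zero.

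Take disjoint finite sets $E_1, \ldots, E_d$, each containing sufficiently many clones of every site in $L_1$. Then each $s_{j,c}$ lies in the image of the multiplication map $\bigotimes_{a \in E_j} (K \oplus V_a) \to \Sigma$. Likewise, each $z_c$ lies in the image of $W \otimes \bigotimes_{a \in E_d} (K \oplus V_a)$. By \eqref{eq:tau}, our tensor is a minor of $T^{E_1 \cup \cdots \cup E_d}$. It thus belongs to $Z(T_\bullet)$, a contradiction.
\end{proof}

\begin{lemma}
The algebra $\cA$ is a product of fewer than $M$ finite dimensional local algebras, and its nilradical $\fn$ satisfies $\fn^M=0$.
\end{lemma}

\begin{proof}
Given $s \in \cA$, apply Lemma~\ref{lem:dependent} with $s_{j,c}=s^{cu^{j-1}}$. We find that $1, s, \ldots, s^{M-1}$ are linearly dependent. Since $\cA$ is finitely generated, it is finite dimensional, and hence a product of local algebras. Taking $s$ to have distinct residues in these factors shows that there are fewer than $M$ of them.

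Suppose $\fn^m \ne 0$ and $\fn^{m+1}=0$, with $m \ge M$. Choose $y_1, \ldots, y_m \in \fn$ with non-zero product. A subproduct with $e$ factors lies in $\fn^e$. It does not lie in $\fn^{e+1}$, as otherwise the full product would vanish. Choose disjoint subsets $J_1, \ldots, J_{d-1}$ of $\{1,\ldots,m\}$ with $\# J_j=(u-1)u^{j-1}$; their sizes add up to $M-1$. Let $s_{j,c}$ be the product of the $y_i$ over some $cu^{j-1}$ indices in $J_j$. The products in Lemma~\ref{lem:dependent} then have the distinct $\fn$-adic orders $0, \ldots, M-1$. They are therefore independent, a contradiction.
\end{proof}

Let $\epsilon$ be a primitive idempotent of $\cA$. For $i \in L_1$ and $w \in V_i$, write $\epsilon w=\xi_i(w)\epsilon+\nu_i(w)$, where $\xi_i \colon V_i \to K$ and $\nu_i \colon V_i \to \fn$ are linear. Since $\fn^M=0$, we have
\begin{displaymath}
\epsilon \prod_{i \in L_1} w_i = \sum_{S \subset L_1,\ \# S<M} \epsilon \prod_{i \in S} \nu_i(w_i) \prod_{i \in L_1 \setminus S} \xi_i(w_i).
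\end{displaymath}
The form $\tau$ factors through $W \otimes \cA$. By Corollary~\ref{cor:rho} and \eqref{eq:tau},
\begin{displaymath}
T_n\Big(z \otimes \bigotimes_{i \in L_1} w_i\Big)=\sum_{\epsilon} \tau\Big(z \otimes \epsilon \prod_{i \in L_1} w_i\Big)
\qquad \text{for } z \in \bigotimes_{i \in P \cup L_0} V_i.
\end{displaymath}
There are fewer than $M$ summands, and each is $(M+r+C)$-local. These bounds do not depend on $n$. \qed

\subsection{The main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Samples are minors, so the samples of a member of $X$ belong to $X$. If the converse fails for every $r$, we can choose tensors $T_n \notin X$ all of whose $n$-samples lie in $X$. For $n \ge r$, all $r$-minors of $T_n$ lie in $X$. Thus every equation of $X$ is a limit equation of $T_\bullet$, and $Z(T_\bullet) \subset X$. This contradicts Theorem~\ref{thm:limit}(a).

Up to relabeling sites, $r$-samples have only $r$ possible formats. Choose finitely many equations for $X$ in each of them. Their pullbacks along the sampling maps, which are linear, cut out every $X(V)$.
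\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dcc}]
Let $X_1 \supset X_2 \supset \cdots$ be a chain with intersection $X$, and let $r$ be given by Theorem~\ref{thm:sample} for $X$. For large $n$, the varieties $X_n$ and $X$ agree in the finitely many formats of $r$-samples. The $r$-samples of any member of $X_n$ then lie in $X$, and so $X_n=X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Clearly (b) implies (a). Assume (a). After enlarging the excluded tensor, we may assume that it has format $(K^u, \ldots, K^u)$ with $d$ sites and $u \ge 1$. Put $U=(K^u)^{\otimes (d-1)}$. A tensor of order $d$ and format $(K^u, \ldots, K^u, U)$ is a bilinear form on $U$. If this form is non-degenerate, then every tensor in the excluded format is obtained from it by a linear map at the last site. So the determinant vanishes on all minors of this format of all members of the class. This condition defines a proper $\Delta$-variety, which proves (b).

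Assume (b), and suppose (c) fails. Choose members $T_n$ such that $T_n$ is not a sum of $n$ tensors that are $n$-local. Then $Z(T_\bullet)$ is contained in the proper $\Delta$-variety given by (b), contradicting Theorem~\ref{thm:limit}(b).

Finally, (c) says that the class is contained in $\sigma_k O_k$. In the format $(K^2, \ldots, K^2)$ with $n$ sites, the dimension of this variety is bounded by a polynomial in $n$. It is therefore proper, and (b) holds.
\end{proof}

Our results concern closed sets, not ideals, and the proofs give no explicit value for $r$ or $k$. We leave two natural strengthenings open.

\begin{question}
Is the ideal of a $\Delta$-variety generated in bounded degree? Are tensors over a finite field well-quasi-ordered by the minor relation? (For tensors of a fixed order, the second question is answered in \cite{BDR}.)
\end{question}

\section{Combinatorial structures} \label{s:family}

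\subsection{Proof of Theorem~\ref{thm:family}}

We show that there is an integer $m$ with the following property. If $T \in \bT_D$ has flattening rank at most $k$, and its contractions along all morphisms $D' \to D$ with $\# \vert D' \vert \le m$ lie in $X$, then $T \in X_D$. We will also see that finitely many objects $D'$ suffice. Since the rank condition is given by equations of degree $k+1$, this proves the theorem.

To see that finitely many objects suffice, note that $\cC$ has only finitely many isomorphism classes of objects of each size. Indeed, the functor $\vert \cdot \vert$ of an $\FI$-concrete category is conservative, so a morphism between objects of equal size is an isomorphism. Given infinitely many non-isomorphic objects of one size, adjoining their unit ideals one at a time would therefore produce a strictly ascending chain of ideal systems.

Suppose that no such $m$ exists. Choose $T_n \in \bT_{D_n} \setminus X_{D_n}$ of flattening rank at most $k$, whose contractions to objects of size at most $n$ lie in $X$. Then $T_n$ has order greater than $n$. Let $u \ge 1$ be minimal such that the determinant $f$ on $\bT(K^u,K^u)$ is a limit equation of $T_\bullet$; we have $u \le k+1$. The derivative $h=\partial f/\partial x_{(u,u)}$ is a determinant of size $u-1$, and so is not a limit equation. Thus, for some $r$, almost all $T_n$ have $r$-frames of one shape and satisfy the hypothesis of Lemma~\ref{lem:reconstruct}.

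Since $d=2$, each form in $A(T_n)$ involves at most one free site. We can therefore record this array as a point $p_n \in K^{\vert D_n \vert \times N}$, with $N$ independent of $n$, as follows.
\begin{itemize}
\item The row of a free site contains the entries of the forms involving that site.
\item The row of the first fixed site contains the entries of the forms involving no free site.
\item For each fixed site there is a \defn{marker} column, equal to 1 in the row of that site and 0 elsewhere.
\end{itemize}
All unused positions are zero.

Let $J_D \subset R^N_D$ consist of the polynomials that, for almost all $n$, vanish on $\phi^*(p_n)$ for every $\phi \colon D \to D_n$. This is an ideal system. By hypothesis it is finitely generated, and it follows that $J_{D_n}$ vanishes at $p_n$ for almost all $n$. Fix one such index $n_0$, and choose an equation $g$ of $X_{D_{n_0}}$ with $g(T_{n_0}) \ne 0$.

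Let $\rho_0$ be $\rho$ followed by restriction to $U \subset K \oplus U$ at each free site. Clear denominators in $g \circ \rho_0$ using a power of $H$, and regard the result as an element of $R^N_{D_{n_0}}$. Multiply it by the marker variables that equal 1 at $p_{n_0}$, and call the product $\tilde{g}$. By Corollary~\ref{cor:rho}, we have $\tilde{g}(p_{n_0}) \ne 0$.

Now consider a morphism $\phi \colon D_{n_0} \to D_n$ with $n \ge \# \vert D_{n_0} \vert$. If $\phi$ does not take each fixed site to the corresponding fixed site, then one of the marker factors vanishes on $\phi^*(p_n)$. Otherwise, let $T'$ be the contraction of $T_n$ along $\phi$ using the frame vectors $v_i$. It inherits a frame, and $\phi^*(p_n)$ records $A(T')$. We have $\rho_0(A(T'))=T'$ by Corollary~\ref{cor:rho}, and $g(T')=0$ by the choice of $T_n$. In both cases $\tilde{g}$ vanishes on $\phi^*(p_n)$. Thus $\tilde{g} \in J_{D_{n_0}}$, a contradiction. \qed

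\begin{example}
The rank hypothesis cannot be dropped. Take $\cC=\FI$ and $U=K^2$, so that the coordinates $x_S$ are indexed by the subsets of $\vert D \vert$. Impose $x_S=0$ for $\# S>2$. On this subspace, contraction restricts the weighted graph $(x_{\{i,j\}})$ to a subset of its vertices and rescales it. So we obtain a tensor family by also requiring that the product of the weights around every cycle vanishes. A polynomial of degree less than $n$ that vanishes on this family vanishes on all weighted $n$-cycles, so there is no degree bound. This is the cycle obstruction of \cite[\S 3.3]{LS}. Theorem~\ref{thm:sample} shows that no such obstruction remains once all minors are allowed.
\end{example}

\subsection{Tree models} \label{ss:phylo}

Suppose $K$ has characteristic zero, and let $G$ be a finite group acting on a finite set $\Omega$. Consider a finite tree with at least one internal vertex, with a finite dimensional $G$-module $V_i$ at each leaf $i$. Choose an equivariant map $a_i \colon \Omega \to V_i^*$ for each leaf, and an invariant function $m_{pp'}$ on $\Omega \times \Omega$ for each internal edge $pp'$. Write $p(i)$ for the neighbor of the leaf $i$. These choices define a tensor
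\begin{displaymath}
\sum_{\omega} \prod_{pp'} m_{pp'}(\omega_p, \omega_{p'}) \bigotimes_i a_i(\omega_{p(i)}),
\end{displaymath}
where $\omega$ runs over the labelings of the internal vertices by $\Omega$. The \defn{equivariant model} is the closure of the set of these tensors. In Theorem~\ref{thm:phylo}, each $V_i$ is the permutation module $K\Omega$.

Write $Y(V)$ for the model of the star with leaf modules $V=(V_i)$. Each internal vertex of a tree partitions the leaves into branches. Draisma and Kuttler \cite{DK1} proved that a tensor lies in the model of the tree if and only if, for each internal vertex, it lies in the model of the star obtained by regarding each branch as a single leaf. It therefore suffices to bound the degrees of equations for $Y(V)$, uniformly in $V$.

\begin{proof}[Proof of Theorem~\ref{thm:phylo}]
Let $U$ be the sum of $\# \Omega$ copies of the regular representation. For a finite set $I$, let $X_I$ be the closure of the set of tensors
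\begin{displaymath}
\sum_{\omega \in \Omega} c_\omega \bigotimes_{i \in I} a_i(\omega),
\end{displaymath}
where the maps $a_i \colon \Omega \to U^*$ are equivariant and the scalars $c_\omega$ are arbitrary. Substituting a vector at one site removes that factor and changes the $c_\omega$. Thus $X$ is a tensor family on $\FI$, of flattening rank at most $\# \Omega$. By Theorem~\ref{thm:family}, it is cut out in bounded degree.

Averaging one of these tensors over $G$ replaces $c$ by an invariant function, which can be absorbed into one of the $a_i$. Since averaging is a linear map, it follows that $Y(U,\ldots,U)$ is the set of invariant tensors in $X_I$. So it too is cut out in bounded degree.

Now let $V$ be arbitrary. We claim that $T \in Y(V)$ if and only if:
\begin{enumerate}[(i)]
\item $T$ is invariant;
\item for each $i$, the map $V_i \to (\bigotimes_{j \ne i} V_j)^*$ defined by $T$ has rank at most $\# \Omega$;
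\item every pullback of $T$ along equivariant maps $U \to V_i$ lies in $Y(U,\ldots,U)$.
\end{enumerate}
Star models are preserved by equivariant pullbacks, and the conditions are clearly necessary. Conversely, suppose they hold. The kernel of the map in (ii) is a submodule. A complementary submodule has dimension at most $\# \Omega$, and so is isomorphic to a summand of $U$. The projection onto this complement thus factors equivariantly as $V_i \to U \to V_i$. Pulling back along these projections does not change $T$, so (iii) gives $T \in Y(V)$. All three conditions are given by equations of bounded degree.
\end{proof}

\end{document}
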